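\documentclass[11pt, oneside, reqno]{amsart}
\usepackage{geometry,amssymb,amsthm,amsmath}
\usepackage[colorlinks=true]{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{definition}[subsubsection]{Definition}
\numberwithin{equation}{subsection}
\newcommand{\bA}{\mathbb A}\newcommand{\bC}{\mathbb C}\newcommand{\bQ}{\mathbb Q}
\newcommand{\bK}{\mathbb K}\newcommand{\bx}{\mathbf x}\newcommand{\bq}{\mathbf q}
\newcommand{\cA}{\mathcal A}\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}\newcommand{\cS}{\mathcal S}\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}\newcommand{\cX}{\mathcal X}\newcommand{\cY}{\mathcal Y}
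\newcommand{\cZ}{\mathcal Z}\newcommand{\sB}{\mathsf B}\newcommand{\sX}{\mathsf X}
\newcommand{\SL}{\mathrm{SL}}\newcommand{\GL}{\mathrm{GL}}\newcommand{\rU}{\mathrm U}
\newcommand{\an}{\mathrm{an}}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Lie}{Lie}\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\Err}{Err}\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\Her}{Her}

\title[The arithmetic Siegel-Weil formula for $\rU(p,q)$]{Heights of special cycles and the arithmetic Siegel-Weil formula for $\rU(p,q)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We compute heights of special cycles on compact unitary Shimura varieties of arbitrary signature $(p,q)$, in every genus $r\le p$. Up to logarithms of a fixed finite set of primes, they are the Fourier coefficients of the derivative of a Siegel Eisenstein series at $s=(p+q-r)/2$. We prove this for the non-degenerate coefficients over any CM field of degree at least four. When the CM field is abelian we prove it for all coefficients, of every rank, which gives Kudla's conjectural arithmetic Siegel-Weil formula for the whole generating series.
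\end{abstract}
\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Kudla's arithmetic Siegel-Weil formula \cite{Kudla} predicts that heights of special cycles are Fourier coefficients of the derivative of an Eisenstein series. Garcia and Sankaran \cite{GS} constructed Green currents for the special cycles on Shimura varieties of type $\rU(p,q)$, and for $q=1$ they matched the archimedean part of the height with the non-holomorphic part of the derivative. They left open an identity between the Faltings height of a special cycle and an explicit constant \cite[\S5.5]{GS}. That identity concerns cycles of all dimensions, whose integral models have vertical and excess components at primes that vary with the cycle.

We prove this identity and its archimedean companion in arbitrary signature, for abelian CM fields. The computation at the finite places, which is the main part of the paper, works for general CM fields. It requires no description of the vertical components and no explicit formula for Siegel series of higher rank.

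\subsection{Main results}
Let $F$ be totally real of degree $d\ge2$, and let $E/F$ be a CM extension with quadratic character $\epsilon$. Let $V$ be a Hermitian space over $E$ of dimension $n=p+q$, of signature $(p,q)$ at one archimedean place and positive definite at the others, with $p,q>0$. The Shimura variety $X$ of $\rU(V)$ has a smooth projective model $\cX$ away from an integer $\Delta$ (see \S\ref{ss:models}). Heights on $\cX$ take values in
\[
\bC_\Delta=\bC\Big/\sum_{\ell\mid\Delta}\overline{\bQ}\log\ell .
\]
There are tautological hermitian bundles $\cE$ and $\cF$ on $\cX$, of ranks $q$ and $p$. Put $\cN=\cE^\vee$ and $c_i=c_i(\cN)$, and let $R$ be the graded polynomial ring over $\bQ$ on the Chern classes of $\cN$ and $\cF$.

Fix $1\le r\le p$ and a Schwartz function $\varphi$ on $V(\bA_f)^r$ that is standard away from $\Delta$. For $T\in\Her_r(E)$ and totally positive $y\in\Her_r(E\otimes\mathbb R)$, the derived special cycle of \cite{Madapusi} and the current of \cite{GS} form an arithmetic cycle $\widehat Z(T,y,\varphi)$ of codimension $rq$. We intersect it with the arithmetic class $\widehat\eta$ of an element $\eta\in R$ of degree $(p-r)q+1$. Define
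\[
a(\eta)=\deg(\eta\,c_{q-1}c_q^{r-1}\mid X),\qquad b(\eta)=h(\widehat\eta\,\widehat e^{\,r}\mid\cX),
\]
where $h$ is the height and $\widehat e$ is the top arithmetic Chern class of $\cN$, normalized as in \S\ref{sss:heights}. Let
\[
E(\tau,\varphi,s)=\sum_TC_T(y,s)\,\bq^T,\qquad s_0=\frac{n-r}2,
\]
be the Siegel Eisenstein series of genus $r$ and parallel weight $n$ attached to $\varphi$.

\begin{theorem}\label{thm:main}
Suppose that $E/\bQ$ is abelian. For every $1\le r\le p$, every $\eta$ as above, and all $T$ and $y$,
\[
\widehat{\deg}\big(\widehat Z(T,y,\varphi)\cdot\widehat\eta\big)=-a(\eta)\,C_T'(y,s_0)+b(\eta)\,C_T(y,s_0)\qquad\text{in }\bC_\Delta .
\]
\end{theorem}

The integer $\Delta$ does not depend on $T$. When $\eta$ is a power of $c_1$ we have $a(\eta)\ne0$ by Hirzebruch proportionality, and the right side is the derivative of a normalized Eisenstein series. For $q=1$ this is the conjecture stated in \cite[\S5.5]{GS} for $s_0>0$, with the normalizations of \S\ref{sss:heights}. For $q\ge2$ the range $r\le p$ contains every genus in which the intersection number is defined.

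Let $I_r\subset R$ be the ideal generated by the $c_j(\cF)$ with $j>p-r$. Every $\eta$ has the same class in the cohomology of $X$ as some element of $I_r$. Put
\begin{equation}\label{eq:rho}
\rho_r=\sum_{l=n-r+1}^{n}\Big(d\log\pi-d\,\frac{\Gamma'}{\Gamma}(l)-2\frac{L'}{L}(l,\epsilon^l)\Big).
\end{equation}

\begin{theorem}\label{thm:nondeg}
Let $E$ be arbitrary. If $1\le r\le p$, $\eta\in I_r$ and $\det T\neq0$, then
\[
\widehat{\deg}\big(\widehat Z(T,y,\varphi)\cdot\widehat\eta\big)=-a(\eta)\big(C_T'(y,s_0)-\rho_r\,C_T(y,s_0)\big)\qquad\text{in }\bC_\Delta .
\]
\end{theorem}

The proofs go as follows. On the generic fibre of a special cycle of rank $r$, the bundle $\cF$ has $r$ independent sections. The height against an element of $I_r$ is therefore a sum of local terms, and Theorem \ref{thm:local} identifies each term with the logarithmic derivative of a Siegel series. The difficult places are the inert ones. In genus one we deform the source of the special homomorphisms, so that the local term becomes an intersection number on a regular surface. In higher genus we fix $r-1$ of the homomorphisms and show that the errors in the formula are the coefficients of a meromorphic Hilbert modular form, of level one at the given place. By induction its coefficients of unit index vanish, and this forces it to be zero. The key to modularity is Proposition \ref{prop:comparison}, which compares different integral extensions of the same special cycles. For degenerate $T$ we also use a theorem of Maillot and R\"ossler \cite{MR}, and this is the only place where $E$ has to be abelian.

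Earlier results concern signatures $(p,1)$ and, for orthogonal groups, $(p,2)$. Complete formulas are known on Shimura curves \cite{KRY} and on a product of modular curves \cite{CZ}. Li and Zhang \cite{LZ} treated the non-degenerate coefficients at the central point. Chen \cite{Chen} treated corank one, and with it the cycles of arithmetic dimension one, over imaginary quadratic fields. Arithmetic volumes, and heights of special divisors, are studied in \cite{BH,Guo}. H\"ormann \cite{Hormann} computed heights in the orthogonal case up to primes depending on $T$. See \cite{BZ} for a recent survey, and \cite{FYZ} for function fields.

Several of our steps have antecedents. Separating horizontal from vertical components and concluding by an uncertainty principle is the strategy of \cite{LZ}; a global form of that principle is used in \cite{MZ}. Enlarging the Hermitian space until special cycles have the expected dimension follows Howard and Madapusi \cite{HM}. The points that occur in genus one are the quasi-canonical liftings of Gross \cite{Gross}. We do not treat the primes dividing $\Delta$, the non-compact case $F=\bQ$, or the central point $q=1$, $r=p+1$.

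\subsection{Notation and conventions}
We write $\bA_f$ for the finite adeles of $F$, $q_v$ for the residue cardinality at $v$, and $\Nm$ for the norm to $\bQ$. The moment matrix of $\bx=(x_1,\dots,x_r)$ is $((x_i,x_j))$, so the form $Q$ of \cite{GS} is twice ours. Weil representations and Eisenstein series are normalized as in \cite{GS}, and $\bq^T=\exp(2\pi i\,\mathrm{tr}(T\tau))$. The dual of a lattice $M$ is $M^\vee$. For an abelian scheme $A$, we write $\Fil(A)$ for the kernel of $H_1^{\mathrm{dR}}(A)\to\Lie(A)$. Chow groups have rational coefficients, extended when a Schwartz function requires it, and dimensions are absolute dimensions.

\section{Special cycles and their heights}

This section defines the two sides of the formula and states the local theorem.

\subsection{Integral models}\label{ss:models}
\subsubsection{}
Fix a CM type $\Sigma$ of $E$, with $\sigma\in\Sigma$ above the indefinite place. Fix a lattice $L\subset V$, a neat level $K\subset\rU(V)(\bA_f)$, and a $K$-invariant $\overline\bQ$-valued Schwartz function $\varphi$. Let $A_0$ be a polarized abelian variety of CM type $(O_E,\Sigma)$, with good reduction everywhere over a number field $\mathbf k\subset\bC$ containing the conjugates of $E$. Choose $\Delta$ even and divisible by the discriminant of $E$ and the degree of the polarization, with $O_E[1/\Delta]$ principal. Away from $\Delta$ we require that $L$ be self-dual, that $K$ be its stabilizer, and that $\varphi$ be the characteristic function of $L^r$.

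The smooth projective scheme $\cX$ over $O_{\mathbf k}[1/\Delta]$ is the fibre over $A_0$ of the moduli space of \cite{RSZ}. It classifies polarized abelian schemes $A$ with $O_E$-action, together with a level structure on the Hermitian space of maps from the Tate module of $A_0$ to that of $A$. The rank of $\Lie(A)_\varsigma$ is $p$ for $\varsigma=\sigma$, $q$ for $\varsigma=\bar\sigma$, and $n$ for the other $\varsigma\in\Sigma$. The complex fibres of $\cX$ are the Shimura varieties $X_1,\dots,X_d$ of the nearby spaces of $V$, each repeated equally often. Put
\[
\cE=\Hom(\Lie(A_0)_\sigma,\Fil(A)_\sigma),\qquad\cF=\Hom(\Lie(A_0)_\sigma,\Lie(A)_\sigma).
\]
Over $\bC$ these are the negative $q$-plane and its orthogonal complement, and we metrize them by $|(\cdot,\cdot)|$. The polarizations identify $\cN$ with $\Hom_{O_E}(\Fil(A_0),\Lie(A))$, whose only non-zero eigenspace belongs to $\bar\sigma$.

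\subsubsection{}\label{sss:derived}
We use the following result of Madapusi \cite[Theorems C and F]{Madapusi}. For abelian schemes $B$ and $A$ with $O_E$-action, over a base on which the discriminant of $E$ is invertible, $\Hom_{O_E}(B,A)$ is the truncation of a quasi-smooth unramified derived scheme with normal bundle $\Hom_{O_E}(\Fil(B),\Lie(A))$. The construction is compatible with base change and products. A finite open and closed part $\cZ$ of this scheme therefore has a virtual pull-back $\cY\mapsto\cZ\cdot\cY$, taking cycles on any scheme over the base to cycle classes on the fibre product. These operations commute with each other, with proper push-forward and with specialization \cite{Khan}, \cite[Ch.~17, 20]{Fulton}.

For $T$ totally positive definite, written $T\gg0$, let $\cZ(T,\varphi)$ classify the tuples $\bx\in\Hom_{O_E}(A_0,A)[1/\Delta]^r$ with moment matrix $T$, weighted by $\varphi(\bx)$. The same symbol denotes its virtual class, of codimension $rq$. Its generic fibre $Z(T,\varphi)$ is the usual special cycle.

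\subsubsection{}\label{sss:heights}
For $\xi\in R$ and a cycle $\cY$ of dimension $\deg\xi$, let $h(\widehat\xi\mid\cY)\in\bC_\Delta$ be the height of \cite{BGS} multiplied by $[E:\bQ]/[\mathbf k:\bQ]$. Let $\widehat e$ be the top Chern class of $\cN$ with the squared norm multiplied by $4\pi e^\gamma$, where $\gamma$ is Euler's constant. Thus, if $Y$ is the generic fibre of $\cY$,
\begin{equation}\label{eq:rescale}
h(\widehat\xi\,\widehat e\mid\cY)=h(\widehat\xi\,\widehat c_q\mid\cY)-d(\gamma+\log4\pi)\deg(\xi c_{q-1}\mid Y).
\end{equation}

Let $T$ have rank $t$. After applying an element of $\SL_r(O_E[1/\Delta])$ to $(T,y,\varphi)$, we may assume that $T=\diag(0,S)$ with $\det S\ne0$. Then $\cZ(T,\varphi)$ means $\cZ(S,\varphi(0,\cdot))$; this is zero unless $S\gg0$, and is $\varphi(0)\cX$ if $t=0$. With $\mathfrak g(T,y,\varphi)$ the current of \cite[\S4.4]{GS}, set
\begin{equation}\label{eq:defdeg}
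\widehat\deg\big(\widehat Z(T,y,\varphi)\cdot\widehat\eta\big)=h\big(\widehat\eta\,\widehat e^{\,r-t}\mid\cZ(T,\varphi)\big)+\sum_{i=1}^d\int_{X_i}\mathfrak g(T,y,\varphi)\wedge\eta .
\end{equation}
This is the expression of \cite[\S5.5]{GS}, except that we have rescaled the metric in $\widehat e$ and used an integral change of basis to put $T$ in block form. Our results hold for every such change of basis.

\subsection{Tautological classes}
Put $\cH=\cE\oplus\cF$, and let $J\subset R$ be generated by the $c_l(\cH)$, $l\ge1$. Elements of $J$ vanish in the cohomology of $X$. With $I_0=0$, the ring $R/(J+I_k)$ is the cohomology of the Grassmannian of $q$-planes in $\bC^{n-k}$. In particular
\begin{equation}\label{eq:split}
\eta\in J+I_r\quad\text{whenever}\quad\deg\eta>(p-r)q .
\end{equation}
Let $\mathsf p_i$ be the $i$-th power sum of the Chern roots of $\cN$.

\begin{lemma}\label{lem:schubert}
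Let $j>p-r$. Then $c_j(\cF)c_q\equiv(-1)^qc_{j+q}(\cH)$ modulo $I_{r-1}$. Modulo $J+I_{r-1}$ we have
\[
c_j(\cF)\,c_{q-1}\equiv c_{j-1}(\cF)\,c_q\equiv(-1)^{q+1}\mathsf p_{j+q-1},
\]
and these vanish unless $j=p-r+1$. Moreover $c_q^{k}I_k\subset J$ for $0\le k\le p$.
\end{lemma}
\begin{proof}
The first assertion follows on expanding $c_{j+q}(\cH)$, and it gives the last by induction. Modulo $J+I_{r-1}$, the Chern polynomials $P(t)$ of $\cE$ and $Q(t)$ of $\cF$ have degrees at most $q$ and $p-r+1$, and satisfy $PQ=1$ and $tP'Q=-\sum_{i\ge1}\mathsf p_it^i$. Compare coefficients in degrees $\ge n-r$.
\end{proof}

\subsection{Eisenstein series}
The results of Kudla and Millson \cite{KM} and the Siegel-Weil formula \cite{Ichino} show that $E(\tau,\varphi,s)$ is regular at $s_0$, that $\beta(T):=C_T(y,s_0)$ is an algebraic number independent of $y$, and that
\begin{equation}\label{eq:geomSW}
\deg\big(\xi\,c_q^{r-t}\mid Z(T,\varphi)\big)=\beta(T)\deg(\xi\,c_q^r\mid X)
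\end{equation}
for $\xi\in R$ of degree $(p-r)q$. If $T\gg0$, then by \cite[\S3.3]{GS}
\begin{equation}\label{eq:betas}
\beta(T,s):=\lim_{u\to\infty}C_T(uy,s)=\mathrm{const}\cdot\frac{\pi^{rds}\,\Nm(\det T)^{s+s_0}}{\prod_{i=0}^{r-1}\Gamma(n-i+s-s_0)^d}\prod_{v<\infty}\cW_{T,v}(s),
\end{equation}
where $\cW_{T,v}$ is the local Whittaker function. Put $\kappa(T)=\beta'(T,s_0)$. For $T=\diag(0,S)$ with $S\gg0$ and $t>0$, let $\kappa(T)=\kappa(S)$, formed in genus $t$ with the restricted section. In the remaining cases put $\kappa(T)=0$.

Let $v\nmid\Delta$. For an integer $i\ge0$, $\cW_{T,v}(s_0+i)$ is the density of representations of $T$ by the self-dual lattice of rank $n+2i$. It vanishes unless $T$ is integral at $v$, and then
\begin{equation}\label{eq:siegel}
\cW_{T,v}(s)=P_T(\sX)\prod_{i=0}^{r-1}L_v(2s+r-i,\epsilon^{n-i})^{-1},\qquad\sX=\epsilon(v)^{n-r}q_v^{-2s}.
\end{equation}
The polynomial $P_T$ is the normalized Siegel series. It is unchanged when a unimodular summand is added to $T$, and for $r=1$ it is $\sum_{i=0}^{v(T)}(\epsilon(v)\sX)^i$; see \cite[\S3]{LZ} and the proof of Proposition \ref{prop:split}. It does not vanish at $s_0$, because $L_v$ represents every integral $T$ of size $r<n$. Put
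\[
\delta_v(T)=\sX\,P_T'(\sX)/P_T(\sX)\big|_{s=s_0}.
\]

\subsection{Local heights}\label{ss:local}
\subsubsection{}
Fix a place of $\mathbf k$ above a prime $\ell\nmid\Delta$. Through $\sigma$ it induces places $w$ of $E$ and $v$ of $F$. Until the end of Section \ref{s:inert} we work over the ring of integers $O$ of a finite extension of $\breve\bQ_\ell$, enlarged as needed. We normalize $\ord(\ell)=1$, and divide degrees of zero-cycles on special fibres by the ramification index.

We let $V$ vary among the spaces of the above kind with a self-dual lattice $L_v$, and allow any neat level $K^v$ and any $\varphi^v$ away from $v$. The models $\cX_V$ are still smooth and projective over $O$. Indeed, at a place $v'\ne v$ above $\ell$, the ranks of $\Lie(A)$ are $n$ times those of $\Lie(A_0)$. Hence $A[v'^\infty]$ is rigid and $\Hom_{O_E}(A_0[v'^\infty],A[v'^\infty])$ is a local system, on which one imposes the level structure (compare \cite{RSZ,MZ}). Abelian schemes are now taken up to isogeny prime to $v$. Degrees and local heights are multiplied by the volume of the level subgroup, so that they do not change when the level shrinks.

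\subsubsection{}
Let $\cG$ and $\cG'$ be vector bundles on a projective $O$-scheme, identified on the generic fibre. The localized Chern character \cite[\S18.1]{Fulton} refines $\xi(\cG)-\xi(\cG')$, for any polynomial $\xi$ in Chern classes, to a secondary class $\widetilde\xi(\cG,\cG')$ with values in cycles on the special fibre. It is transitive in $(\cG,\cG')$, obeys the Leibniz rule, and commutes with push-forward and virtual pull-back. Its degree measures the change of height caused by the change of model. On an integral flat scheme it can be computed, after a modification, from compatible full flags; for line bundles $\widetilde c_1$ is the divisor of the map $\cG'\dashrightarrow\cG$. In particular $\widetilde c_j=0$ if the rank is less than $j$.

From now on fix
\[
\eta=c_j(\cF)\,\eta',\qquad\partial\eta=c_{j-1}(\cF)\,\eta',\qquad j>p-r .
\]
Consider a projective $O$-scheme with bundles $\cN$ and $\cF$, whose generic fibre has dimension $\deg\eta-1$. A \emph{frame} is a decomposition $\cF=\cO^k\oplus Q$ on the generic fibre, with $Q$ of rank less than $j$. A cycle class $\cZ$ of dimension $\deg\eta$ is uniquely the sum of a horizontal cycle and a class on the special fibre.

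\begin{definition}
The local height $\lambda(\cZ)$ is additive in $\cZ$. For a vertical class it is $\deg(\eta\cap\cZ)$. For a horizontal component $\cY$ it is $\deg\big(\eta'\,\widetilde c_j(\cF,\cO^k\oplus\cQ)\cap\cY\big)$, where $\cQ$ extends $Q$ to a modification of $\cY$.
\end{definition}

This is independent of $\cQ$, since $\widetilde c_j$ vanishes in rank less than $j$. It is compatible with push-forward, and is unchanged when a trivial summand is added to $\cF$ and to the frame. Transitivity and the Leibniz rule give two further properties.
\begin{enumerate}
\item[(L1)] Changing the models of $\cN$ and $\cF$ changes $\lambda(\cZ)$ by $\deg(\widetilde\eta\cap\cZ)$.
\item[(L2)] Multiplying the frame by a constant matrix $g$ adds $\ord(\det g)\deg(\partial\eta\mid Z)$.
\end{enumerate}
The cycle $\cZ(T,\varphi)$ is framed by $\Lie(\bx)\colon\cO^r\to\cF$, with $Q$ the kernel of the Lie map of the adjoint $\bx^\dagger$.

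\begin{theorem}\label{thm:local}
Let $1\le r\le p$, and let $T\gg0$ be integral at $v$. Then
\[
\lambda(\cZ(T,\varphi))=\delta_v(T)\,\deg(\partial\eta\mid Z(T,\varphi)).
\]
\end{theorem}

\subsubsection{}\label{sss:err}
Write $\Err(T,\varphi^v)$ for the left side minus the right, and set it to zero if $T$ is not integral. By (L2) we may change basis by any element of $\GL_r(E)\cap\GL_r(O_{E,v})$. Moreover $\Err(T,\cdot)$ is a $\rU(V)(\bA_f^v)$-invariant distribution on the tuples with moment matrix $T$, which form a single orbit. Hence it vanishes as soon as it vanishes on one function $\varphi^v\ge0$ that is non-zero on this orbit.

\section{Split places and genus one}

Here we prove the cases of Theorem \ref{thm:local} that follow directly from deformation theory, and record a bound on dimensions.

\subsection{Split places}
\begin{proposition}\label{prop:split}
Theorem \ref{thm:local} holds if $v$ splits in $E$.
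\end{proposition}
\begin{proof}
The obstruction bundle belongs to $\bar\sigma$, which induces $\bar w\ne w$. Hence $O_E$-linear maps $A_0[w^\infty]\to A[w^\infty]$ lift uniquely through nilpotent thickenings. Let $H$ be the group of these maps at a closed point. We claim that $\Lie\colon H\otimes_{O_w}\overline{\mathbb F}_\ell\to\cF$ is injective.

Let $D$ be the module of maps between the $\sigma$-parts of the covariant Dieudonn\'e modules. Conjugation by Frobenius, iterated through the embeddings above $w$, is a semilinear operator $\phi$ with $H=D^{\phi=1}$. By the signature condition each step is bijective except the one at $\sigma$. That step is integral, and it sends a map to a multiple of $\ell$ exactly when the map vanishes on Lie algebras. So $\phi$ modulo $\ell$ factors through $\cF$. Since $H\otimes\overline{\mathbb F}_\ell$ injects into $D/\ell D$ and $\phi$ is bijective on its image, the claim follows.

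At a closed point of $\cZ(T,\varphi)$, write $\bx=\bx'g$, where $\bx'$ spans a saturated submodule of $H$ and $g\in\GL_r(E)$ is a unit at $\bar w$. The locus where $\bx'$ is integral is closed, and is open by the lifting property. So the same $g$ works on the whole connected component, and there $\Lie(\bx')$ spans a trivial subbundle of $\cF$. The local height for the frame $\bx'$ is zero. By (L2) the component contributes $w(\det g)$ times the degree of $\partial\eta$ on its generic fibre.

It remains to average $w(\det g)$ over the generic fibre. By the Siegel-Weil formula the weights are local densities. A tuple in $L_v^r$ is a pair $(x,x^*)$ of integral $n\times r$ matrices, with moment matrix ${}^tx^*x$. Fix a coset $\GL_r(O_w)g$ with $w(\det g)=i$. The matrices $x$ with $xg^{-1}$ primitive have volume $q_v^{-in}$ times that of the primitive ones. For each of them, the density of $x^*$ is $q_v^{ir}$ if $Tg^{-1}$ is integral, and zero otherwise. Therefore $P_T(\sX)=\sum_g\sX^{w(\det g)}$, summed over the cosets with $g$ and $Tg^{-1}$ integral, and the average is $\delta_v(T)$.
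\end{proof}

\subsection{A bound on dimensions}
\begin{lemma}\label{lem:dim}
Let $Z$ be an integral subscheme of the special fibre of $\cX_V$. If there are $t\le p$ linearly independent homomorphisms $A_0\to A$ at its geometric generic point, then $Z$ has codimension at least $\min(tq,\,p-t+1)$ in that fibre.
\end{lemma}
\begin{proof}
Replace $Z$ by a smooth scheme \'etale over it, so that the images of the homomorphisms generate an abelian subscheme $A_1\subset A$ of dimension $td$. Then $H_1^{\mathrm{dR}}(A_1)$ is a horizontal subbundle of $H_1^{\mathrm{dR}}(A)$, of rank $t$ at each embedding, with the induced Hodge filtration. The signature condition determines this filtration away from $\sigma$ and $\bar\sigma$. Hence $\Fil(A_1)_\sigma$ and $\Fil(A_1)_{\bar\sigma}$ have ranks $b$ and $t-b$ for some $b$.

The tangent space of $\cX_V$ is $\Hom(\Fil(A)_\varsigma,\Lie(A)_\varsigma)$ for either $\varsigma\in\{\sigma,\bar\sigma\}$, and vectors tangent to $Z$ map $\Fil(A_1)$ into $\Lie(A_1)$. If $b=0$, this imposes $tq$ conditions at $\bar\sigma$. If $b>0$, it imposes $b(p-t+b)$ conditions at $\sigma$.
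\end{proof}

\subsection{Genus one}
From now until the end of Section \ref{s:inert}, $v$ is inert, with uniformizer $\varpi\in F$.

\subsubsection{}\label{sss:disc}
Let $A_0'$ be a CM abelian scheme over $O$, principally polarized at $v$, whose type is obtained from $\Sigma$ by replacing $\sigma$ with $\bar\sigma$. Then $A_0\times A_0'$ has signature $(1,1)$. Let $B$ be the universal polarized deformation of its special fibre, over $\cM=\operatorname{Spec}O[[t]]$, where $t=0$ corresponds to $A_0\times A_0'$. Let $e$ be the projector onto $A_0$.

The obstruction to lifting a self-adjoint endomorphism lies in a line bundle, so the locus where $\varpi^ke$ lifts has a single equation $f_k$. We may take $f_0=t$. Modulo $t^2$ the obstruction is additive, so $f_k=tg_k$ with $\ord g_k(0)=k$. The argument of Lemma \ref{lem:dim}, applied to the image of $\varpi^ke$, shows that $f_k$ does not vanish on the whole special fibre. Its zeros on the generic fibre are simple, because abelian varieties with complex multiplication are rigid.

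Say that a geometric point $z$ of the generic fibre has \emph{conductor} $k$ if $k$ is minimal with $f_k(z)=0$. Weierstrass preparation, applied to $g_k/g_{k-1}$, gives
\begin{equation}\label{eq:cond}
\sum_{z\text{ of conductor }k}\ord t(z)=1\qquad(k\ge1).
\end{equation}

\begin{proposition}\label{prop:genusone}
Theorem \ref{thm:local} holds for $r=1$.
\end{proposition}
\begin{proof}
Write $T=m$ and $\cZ=\cZ(m,\varphi)$. Both sides vanish if $j>p$, so let $j=p$. Let $\cZ^B$ be the derived scheme over $\cM\times\cX_V$ of homomorphisms $\xi\colon B\to A$ with $\xi^\dagger\xi=me$, weighted by the value of $\varphi^v$ on the $A_0$-component of $\xi$. It is finite over $\cM\times\cX_V$, has normal bundle $\cN\oplus\cF$, and its truncation lies over $f_{v(m)}=0$. Its derived fibre $\cZ_0$ at $t=0$ is the product of $\cZ$ with the zero component of $\Hom_{O_E}(A_0',A)$. The latter is locally the derived zero locus of the zero section of $\cF$. Hence the homotopy sheaves of $\cZ_0$ are
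\begin{equation}\label{eq:E1}
\pi_*\cO_{\cZ_0}=\pi_*\cO_\cZ\otimes\wedge^*\cF^\vee .
\end{equation}

Over a point $z$ of the generic fibre of $\cM$, the truncation of $\cZ^B$ is a smooth special cycle $Z_z$. Let $n_z$ be the degree on $Z_z$ of $\eta'$ times the top Chern class of the excess bundle. We first show that
\begin{equation}\label{eq:bockstein}
\lambda(\cZ)=\sum_{z\ne0}n_z\ord t(z).
\end{equation}
Choose $\zeta\in K_0(\cX_V)_\bQ$ whose Chern character is $\eta'$ plus terms of higher degree. Put $M=\pi_*\cO_{\cZ^B}$, and consider the Bockstein spectral sequence for multiplication by $t$. Its first page is \eqref{eq:E1} and its limit is $(M/M[t^\infty])/t$.

The obstruction to lifting $(x,0)$ modulo $t^2$ is $t\Lie(x)\in t\cF$, up to a unit of $O$. So on the generic fibre the first differential is the Koszul differential of $\Lie(x)$, which is exact there. Two differentials on \eqref{eq:E1} that agree and are exact on the generic fibre give the same Euler characteristic: they agree on the torsion-free quotient, and the Euler characteristic of the torsion subcomplex does not depend on the differential. Hence $\chi(\zeta\otimes E^2)$ can be computed with the Koszul differential. The leading term of $\cO_\cZ$ is the virtual class, and that of the Koszul complex is the localized top Chern class of $(\cF,\Lie(x))$. By Riemann-Roch, $\chi(\zeta\otimes E^2)=\lambda(\cZ)$.

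All later pages are supported on the special fibre, so this equals $\chi(\zeta\otimes E^\infty)$. By the projection formula, the latter is the intersection number on $\cM$ of $t=0$ with the divisor of the derived direct image of $\zeta\otimes M/M[t^\infty]$. That divisor is supported on $g_{v(m)}=0$, so it is horizontal. Its multiplicity at $z$ is $n_z$, by Hirzebruch-Riemann-Roch on $Z_z$. This proves \eqref{eq:bockstein}.

Now let $z$ have conductor $k\le v(m)$. The projector $e$ defines a quotient $eB_z$ of $B_z$ with complex multiplication, and $Z_z$ classifies the homomorphisms $eB_z\to A$ of norm $m$. It is therefore a special cycle for the Hermitian space $V_z=\Hom_E(H_1(eB_z),H_1(A))$. Away from $v$, specialization identifies $V_z$ with $V$. The $v$-adic Tate module $\mathsf T$ of $B_z$ is self-dual, so the dual of $e\mathsf T$ is $\mathsf T\cap e\mathsf T=\varpi^ke\mathsf T$. The lattice in $V_z$ at $v$ is thus $L_v$ with its form multiplied by $\varpi^k$.

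According to the CM type of $eB_z$, the normal bundle of $Z_z$ in $X$ is $\cN$ or $\cF$, and the excess class is $c_{p-1}(\cF)$ or $c_{q-1}$. By \eqref{eq:geomSW} for $V_z$ and Lemma \ref{lem:schubert}, in both cases $n_z$ is $a(\eta)$ times the $m$-th Eisenstein coefficient of $V_z$. The scaled lattice has Weil index $(-1)^{kn}$ and volume $q_v^{-kn}$, and rescaling the norm contributes $q_v^k$ to the density. With $\mathsf y=(-1)^nq_v^{1-n}$, which is the value of $-\sX$ at $s_0$, we find
\[
n_z=n_0\,\mathsf y^k\,\frac{P_{m/\varpi^k}}{P_m}=n_0\,\frac{\mathsf y^k+\dots+\mathsf y^{v(m)}}{1+\dots+\mathsf y^{v(m)}} .
\]
By \eqref{eq:cond} and \eqref{eq:bockstein}, $\lambda(\cZ)=n_0\sum i\mathsf y^i/\sum\mathsf y^i=\delta_v(m)\deg(\partial\eta\mid Z(m,\varphi))$.
\end{proof}

\section{Inert places}\label{s:inert}

We extend the formula of genus one to Shimura varieties with bad reduction at $v$, up to modular forms, and then deduce Theorem \ref{thm:local} by induction on $r$.

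\subsection{Modular families}
Let $\bK$ be the fraction field of the ring of formal series $\sum a_m\bq^m$, where $m$ runs over the totally non-negative elements of a fractional ideal of $F$. Let $\cA\subset\bK$ be the space of quotients of holomorphic Hilbert modular forms on congruence subgroups, of a given parallel weight; the weight will always be the dimension of the Hermitian space at hand. The action $f\mapsto f|g^{-1}$ of $\SL_2(F)$ on $\cA$ extends to a smooth action of $\SL_2(\bA_f)$. For the upper triangular subgroup $\sB$, the action of $\sB(F)$ extends to $\bK$. Put $K'=\SL_2(O_{F,v})$.

Let $\cT$ be a representation of $K'$ and $\cS$ a representation of $\sB(\bA_f^v)$. Call a linear map $\Psi\colon\cT\otimes\cS\to\bK$ \emph{modular} if it takes values in $\cA$ and is equivariant for $K'\times\sB(\bA_f^v)$. Write $\Psi\equiv\Psi'$ if $\Psi-\Psi'$ is modular. For example, the theta series $\theta_U$ of a totally positive definite space $U$ is modular.

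\begin{lemma}\label{lem:iwasawa}
Let $\cT$ be a representation of $\SL_2(F_v)$ generated by a $K'$-stable subspace $\cT_0$. If $\Psi\colon\cT\otimes\cS\to\bK$ is $\sB(F)$-equivariant and is modular on $\cT_0\otimes\cS$, then it is modular.
\end{lemma}
\begin{proof}
Write $g\in\SL_2(F_v)$ as $b_vk$, with $b=b_vb^v\in\sB(F)$ and $k\in K'$. For $\phi\in\cT_0$,
\[
\Psi(g\phi\otimes\varphi)=b\,\Psi(k\phi\otimes(b^v)^{-1}\varphi)=g\,\Psi(\phi\otimes\varphi).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:vanish}
If $f=\sum a_m\bq^m\in\cA^{K'}$ has non-zero weight, and $a_m=0$ whenever $v(m)\le0$, then $f=0$.
\end{lemma}
\begin{proof}
The series is invariant under translation by any $b\in F$ with $v(b)=-1$ that is sufficiently divisible elsewhere. So $f$ is fixed by an element of $\SL_2(F_v)$ outside $K'$, and hence by all of $\SL_2(F_v)$. By strong approximation its stabilizer in $\SL_2(F)$ is dense in $\SL_2(\mathbb R)^d$. A meromorphic function invariant under $\SL_2(\mathbb R)^d$ in non-zero weight vanishes.
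\end{proof}

\subsection{Charts}
\subsubsection{}
Let $W$ have signature $(p',q)$ and dimension $n'$, where $p'=p-r+1$. A \emph{chart} for $W$ consists of a totally positive definite space $U$ and a self-dual lattice $L\subset W_v\oplus U_v$. Put $M=L\cap W_v$ and $\Lambda=L\cap U_v$. Then $L$ identifies $M^\vee/M$ with $\Lambda^\vee/\Lambda$. The space $\cS_M\subset\cS(W_v)$ spanned by the characteristic functions $1_\mu$ of the cosets $\mu\in M^\vee/M$ is stable under $K'$.

If the level fixes $L$, the Shimura variety $X_W$ maps to the generic fibre of the smooth model $\cX_{W\oplus U}$ defined by $L$. Given finitely many charts, choose a normal flat projective model $\cY$ of $X_W$ to which all these maps extend. Let $A_L$ be the pull-back of the universal abelian scheme. Since $\cY$ is normal, homomorphisms of abelian schemes extend from its generic fibre. So the vectors of $U$ are quasi-homomorphisms $A_0\to A_L$, and up to isogeny the complementary factor of $A_L$ is independent of the chart.

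Over a connected $\cY$-scheme, every $x\colon A_0\to A_L$ is a sum $u+x'$ with $u\in U$ and $x'\perp U$. Given $\mu$, choose $u\in U$ in the corresponding coset of $\Lambda$. Let $\cZ_L(m,1_\mu\otimes\varphi)$ classify the homomorphisms $u+x'$ with $(x',x')=m$, weighted by $\varphi(x')$, where $\varphi\in\cS(W(\bA_f^v))$ is fixed by the level. Translation shows that this is independent of $u$. Extending linearly to $\phi\in\cS_M$, we obtain integral extensions $\cZ_L(m,\phi\otimes\varphi)$ of the special cycles of $X_W$.

\begin{lemma}\label{lem:vertical}
If $\Gamma$ is a $q$-cycle on the special fibre of $\cY$, then
$\phi\otimes\varphi\mapsto\sum_m\deg(\cZ_L(m,\phi\otimes\varphi)\cdot\Gamma)\,\bq^m$ is modular.
\end{lemma}
\begin{proof}
Call this map $\Psi$. For every $\varphi_U\in\cS(U(\bA_f^v))$, the series
\begin{equation}\label{eq:thetadec}
\sum_\mu\Psi(1_\mu\otimes\varphi)\,\theta_U(1_\mu\otimes\varphi_U)
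\end{equation}
is the pairing of the image of $\Gamma$ with the generating series of special cycles on $\cX_{W\oplus U}$. This model is smooth and proper, so the pairing depends only on the cohomology classes of the cycles on the generic fibre. By \cite{KM}, \eqref{eq:thetadec} lies in $\cA^{K'}$ and is $\SL_2(\bA_f^v)$-equivariant in $\varphi\otimes\varphi_U$.

As the support of $\varphi_U$ shrinks to a vector $u\in U$ in the coset $\mu_0$, the series $\theta_U(1_\mu\otimes\varphi_U)$ tends coefficientwise to $\bq^{(u,u)}$ for $\mu=\mu_0$, and to zero otherwise. Hence there are functions $\varphi_{U,i}$ for which the square matrix $(\theta_U(1_\mu\otimes\varphi_{U,i}))$ is invertible over $\bK$. Cramer's rule shows that $\Psi$ takes values in $\cA$, and uniqueness of the solution shows that it is equivariant.
\end{proof}

\subsubsection{}
Assume from now on that $\varphi(0)=0$, and put
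\[
\Psi_L(\phi\otimes\varphi)=\sum_m\lambda\big(\cZ_L(m,\phi\otimes\varphi)\cdot\cY\big)\,\bq^m .
\]
Here we use any extensions to $\cY$ of the bundles $\cN$ and $\cF\oplus\cO^k$ on $X_W$, and the frame given by $x'$ and $\cO^k$. By (L1) and Lemma \ref{lem:vertical}, applied to $\Gamma=\widetilde\eta\cap\cY$, these choices affect $\Psi_L$ only by a modular map.

To define its analytic counterpart, let $I(s)$ be the representation of $\SL_2(F_v)$ on functions transforming on the left by $\epsilon^{n'}(a)|a|^{2s+1}$ under $\diag(a,a^{-1})$, and invariant under the unipotent radical of $\sB$. Note that $s_0=(n'-1)/2$. Each $\phi\in\cS(W_v)$ has a standard section $\Phi_\phi(s)$, equal to $g\mapsto(g\phi)(0)$ at $s_0$. By \eqref{eq:geomSW} we can write
\[
\deg(\partial\eta\mid Z(m,\phi\otimes\varphi))=\cW_m(\Phi_\phi,s_0)\,d_m(\varphi),
\]
where $d_m(\varphi)$ is a constant times the product of the Whittaker functions away from $v$. For any holomorphic section $\Phi$, put
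\[
\mathrm{Eis}(\Phi\otimes\varphi)=\sum_m\cW_m(\Phi,s_0)d_m(\varphi)\bq^m,\qquad
\Psi^\an(\Phi\otimes\varphi)=\frac{-1}{2\log q_v}\sum_m\cW'_m(\Phi,s_0)d_m(\varphi)\bq^m .
\]
The first map is modular, since it is an Eisenstein series of weight $n'\ge2$ over $F\ne\bQ$ with zero constant term.

\subsection{Comparison of charts}
\begin{proposition}\label{prop:comparison}
Suppose that $W_v$ contains a self-dual lattice $M_0$. For every chart $L$ and every $\varphi$ with $\varphi(0)=0$, the map
\[
\phi\mapsto\Psi_L(\phi\otimes\varphi)-\Psi^\an(\Phi_\phi\otimes\varphi)
\]
is a $K'$-equivariant map from $\cS_M$ to $\cA$.
\end{proposition}

For the chart $M_0$, with $U=0$, Proposition \ref{prop:genusone} and \eqref{eq:siegel} show that the difference is a constant multiple of $\mathrm{Eis}$, so it is modular. To pass to other charts we construct a single $\sB(F)$-equivariant map that computes them all. The proof occupies the rest of this subsection.

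\subsubsection{}\label{sss:choices}
Let $U_0=E^k$ with $k=(n'+1)q$, let $\mathbf e$ be its orthonormal basis, and let $L_0$ be its standard lattice at $v$. Put $W^\sharp=W\oplus U_0$.

Let $K_0$ be the stabilizer of $M_0$, and let $\bar\phi$ denote the average of $\phi$ over $K_0$. The $K_0$-orbit of a vector is determined by its norm and its divisibility. So the $K_0$-invariant Schwartz functions are spanned by the $\sB(F_v)$-translates of $1_{M_0}$. Choose finitely many $g_i\in\sB(F_v)$ such that the span of the $g_i1_{M_0}$ contains $\bar\phi$ for all $\phi\in\cS_M$. Then choose $c$ so large that $N=\varpi^cM_0$ satisfies
\[
N\subset M,\qquad g_i1_{M_0}\in\cS_N,\qquad g_i^{-1}1_{L_0}\in\cS_{\varpi^cL_0}.
\]
Let $K''\subset\rU(W^\sharp_v)$ be the group of isometries of $N^\sharp=N\oplus L_0$ that act trivially on $N^{\sharp\vee}/N^\sharp$.

Gluing $N$ to a second copy of itself gives a self-dual lattice $L_1\subset W_v\oplus E_v^{n'}$ with $L_1\cap W_v=N$. In the same way we obtain a self-dual $L_2\subset U_{0,v}\oplus E_v^k$ with $L_2\cap U_{0,v}=\varpi^cL_0$. We use the following finitely many charts for $W^\sharp$:
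\begin{equation}\label{eq:charts}
L^\circ=L_1\oplus L_0,\qquad gL\oplus L_0\quad(g\in K_0),\qquad M_0\oplus L_2 .
\end{equation}
The group $K''$ fixes those of the first two kinds. It need not fix the third. However, for $h\in K''$ we have $(h^{-1}-1)M_0\subset\varpi^cN^\sharp\subset M_0\oplus L_2$, so that
\begin{equation}\label{eq:contains}
M_0\subset h(M_0\oplus L_2).
\end{equation}

Let $\varphi_0$ be the characteristic function of a lattice in $U_0(\bA_f^v)$. Choose a level $K^\sharp$ with $K^\sharp_v\subset K''$ fixing the charts \eqref{eq:charts}, and with $K^{\sharp v}$ fixing $\varphi\otimes\varphi_0$. Let $\cS$ be the space of $K^{\sharp v}$-invariant Schwartz functions on $W^\sharp(\bA_f^v)$ that vanish on $U_0(\bA_f^v)$. Let $\cX^\circ$ be the smooth model defined by $L^\circ$, and let $\cY^\circ$ be its normalization in $X_{W^\sharp}$, which is finite over $\cX^\circ$. Let $\cY^\sharp\to\cY^\circ$ be a normal modification to which all the charts extend.

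\subsubsection{}
Over $\cY^\circ$, let $\cD$ be the derived scheme of orthonormal $k$-tuples of homomorphisms $A_0\to A_{L^\circ}$ that are orthogonal to $E^{n'}$ and lie in $K^{\sharp v}\mathbf e$ away from $v$. The group $K''$ acts transitively on the orthonormal $k$-tuples in $N^\sharp$. Indeed the full isometry group does, by Witt's theorem, and $K_0$ surjects onto the isometries of $N^\vee/N$. Hence the generic fibre $D$ is a disjoint union of Shimura varieties $D_h$ for $W$, each embedded in $X_{W^\sharp}$ by right translation by some $h\in K''$. We divide degrees and local heights on $D$ by the sum of the inverse volumes of their level subgroups. A sum over the $D_h$ is then a weighted average of normalized quantities on $X_W$.

For $\psi\in\cS(W_v^\sharp)^{K''}\otimes\cS$, let $\overline Z(m,\psi)$ be the normalization of $\cY^\sharp$ in the special cycle $Z(m,\psi)$, with the same weights. Define
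\[
\Psi^\sharp(\psi)=\sum_m\lambda\big(\cD\cdot\overline Z(m,\psi)\big)\,\bq^m .
\]
Since $\psi$ vanishes on $U_0$, the generic fibre of the intersection consists of special cycles of $D$, attached to the non-zero $W$-components $x'$ of the vectors. We use the bundles of $\cX^\circ$, framed by $x'$, the $k$-tuple, and the basis of $E^{n'}$.

\begin{lemma}\label{lem:sharp}
Let $L'$ be one of the charts \eqref{eq:charts}, and let $M'=L'\cap W_v^\sharp$. On $\cS_{M'}^{K''}\otimes\cS$ we have
\[
\Psi^\sharp(\psi)\equiv\sum_m\lambda\big(\cZ_{L'}(m,\psi)\cdot\overline D\big)\,\bq^m,
\]
where $\overline D$ is the horizontal part of $\cD\cdot\cY^\sharp$.
\end{lemma}
\begin{proof}
Write $\cZ_{L'}(m,\psi)\cdot\cY^\sharp=\overline Z(m,\psi)+\Gamma_m$ and $\cD\cdot\cY^\sharp=\overline D+\Gamma$, with $\Gamma_m$ and $\Gamma$ vertical. Since virtual pull-backs commute,
\[
\lambda(\cD\cdot\overline Z(m,\psi))+\deg(\eta\cap\cD\cdot\Gamma_m)=\lambda(\cZ_{L'}(m,\psi)\cdot\overline D)+\deg(\cZ_{L'}(m,\psi)\cdot(\eta\cap\Gamma)).
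\]
The last term gives a modular map, by Lemma \ref{lem:vertical}.

The second term depends only on the push-forward of $\Gamma_m$ to $\cY^\circ$. At each point of the support of $\Gamma_m$ there is a non-zero quasi-homomorphism $A_0\to A_{L^\circ}$ orthogonal to $E^{n'}$, so there are $n'+1$ independent ones. The signature of $\cX^\circ$ is $(p'+k+n',q)$. By Lemma \ref{lem:dim} and the choice of $k$, the image of the support in $\cY^\circ$ has dimension at most $(p'+k-1)q$. The dimension of $\Gamma_m$ is $(p'+k-1)q+1$, so the push-forward is zero.
\end{proof}

\subsubsection{}
On $D_h$ the chart $L'$ restricts to the chart $hL'$ for $W$. If $L'=gL\oplus L_0$, then $hL'=L'$ and the abelian scheme is $A_{gL}\times A_0^k$. Translation by $g$ identifies the charts $gL$ and $L$. Lemma \ref{lem:sharp} therefore gives $\Psi^\sharp(g\phi\otimes1_{L_0})\equiv\Psi_L(\phi)\theta_{U_0}(1_{L_0})$ on $\cS_M$, where the variable in $\cS$ is suppressed. Averaging over $g$,
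\begin{equation}\label{eq:first}
\Psi^\sharp(\bar\phi\otimes1_{L_0})\equiv\Psi_L(\phi)\,\theta_{U_0}(1_{L_0})\qquad(\phi\in\cS_M).
\end{equation}

If $L'=M_0\oplus L_2$, then by \eqref{eq:contains} the self-dual lattice $M_0$ splits off from $hL'$. So over each $D_h$ the abelian scheme is the product of $A_{M_0}$ and a constant one. Let $\cT_1$ be the $K'$-stable space of $\phi_0\in\cS_{\varpi^cL_0}$ for which $1_{M_0}\otimes\phi_0$ is $K''$-invariant. Lemma \ref{lem:sharp} and the known case of the chart $M_0$ give
\begin{equation}\label{eq:second}
\Psi^\sharp(1_{M_0}\otimes\phi_0)\equiv\Psi_{M_0}(1_{M_0})\,\theta_{U_0}(\phi_0)\equiv\Psi^\an(\Phi_{1_{M_0}})\,\theta_{U_0}(\phi_0)\qquad(\phi_0\in\cT_1).
\end{equation}

\subsubsection{}
Let $\widetilde\cS$ be the $\SL_2(F_v)$-module of pairs $(\phi,\Phi)$, where $\phi\in\cS(W_v)$ and $\Phi$ is a holomorphic section modulo $(s-s_0)^2$ with $\Phi(s_0)=\Phi_\phi(s_0)$. It is an extension of $\cS(W_v)$ by $I(s_0)$. Let $\cT\subset\widetilde\cS\otimes\cS(U_{0,v})$ be the submodule generated by
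\[
\cT_0=I(s_0)\otimes\cS(U_{0,v})\ \oplus\ (1_{M_0},\Phi_{1_{M_0}})\otimes\cT_1 .
\]
It projects into $\cS(W_v^\sharp)^{K''}$, so $\Psi=\Psi^\sharp-\Psi^\an\theta_{U_0}$ is defined on $\cT\otimes\cS$. On the first summand of $\cT_0$ it is a multiple of $\mathrm{Eis}\cdot\theta_{U_0}$, and on the second it is modular by \eqref{eq:second}.

The map $\Psi$ is $\sB(F)$-equivariant. This is clear for unipotent elements. Applying $\diag(a,a^{-1})$ leaves the cycles $\overline Z$ unchanged apart from their indexing, and divides $x'$ by $a$. By (L2), the failure of equivariance of $\Psi^\sharp$ is $-v(a)\,\mathrm{Eis}\cdot\theta_{U_0}$. On the other side,
\[
\cW_m(\diag(a,a^{-1})\Phi,s)=\epsilon_v^{n'}(a)\,|a|_v^{1-2s}\,\cW_{a^2m}(\Phi,s),
\]
and differentiating $|a|_v^{-2s}$ shows that $\Psi^\an\theta_{U_0}$ fails by the same amount.

By Lemma \ref{lem:iwasawa}, $\Psi$ is modular on $\cT$. The function $g_i1_{M_0}\otimes1_{L_0}$ is $K''$-invariant, and $K''$ commutes with $g_i$, so $g_i^{-1}1_{L_0}\in\cT_1$. Hence $\cT$ contains every lift of $g_i1_{M_0}\otimes1_{L_0}$. In particular it contains $(\bar\phi,\Phi_\phi)\otimes1_{L_0}$ for all $\phi\in\cS_M$; here $\Phi_{\bar\phi}=\Phi_\phi$, and this element is $K'$-equivariant in $\phi$. Evaluate $\Psi$ on it and on $\varphi\otimes\varphi_0$, apply \eqref{eq:first}, and divide by the non-zero $K'$-invariant form $\theta_{U_0}(1_{L_0}\otimes\varphi_0)$. This proves Proposition \ref{prop:comparison}. \qed

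\subsection{Proof of Theorem \ref{thm:local}}
\subsubsection{}
We argue by induction on $r$, for all $V$ at once. Let $r\ge2$, and let $T_0\gg0$ be integral at $v$. The upper left block $T^\flat$ of size $r-1$ has determinant $\det T_0\cdot(T_0^{-1})_{rr}$. A Hermitian space of dimension at least two over $E_v$ represents every element of $F_v^\times$. So after a change of basis that is integral and invertible at $v$, we may assume that $v(\det T^\flat)$ is even.

Choose $(\bx^\flat,x_0)\in V^r$ with moment matrix $T_0$. Let $U$ be the span of $\bx^\flat$, put $W=U^\perp$, and write $x_0=u_0+x_0'$. Then $W_v$ contains a self-dual lattice. Take non-negative functions $\varphi_U$ and $\varphi_W$ away from $v$, non-zero at $u_0$ and $x_0'$, with $\varphi_W(0)=0$. Let $K^v$ fix $\varphi=\varphi_U\otimes\varphi_W$, and let $\varphi^\flat$ be the characteristic function of $K^v\bx^\flat$. Consider
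\[
f=\sum_{T=\left(\begin{smallmatrix}T^\flat&*\\ *&m\end{smallmatrix}\right)}\Err(T,\varphi^\flat\otimes\varphi)\,\bq^m .
\]
Such matrices $T$ correspond to pairs $(u,m')$ with $u\in U$ and $m=m'+(u,u)$. Only those with $m'\gg0$ occur. We claim that $f\in\cA^{K'}$.

\subsubsection{}
We begin with the analytic side. For an integral lattice $\Lambda\subset U_v$ containing $\bx^\flat$, let $\Xi_\Lambda(u)$ be the standard section of $I(s)$ whose value at $k\in K'$ is $(k^{-1}1_\Lambda)(u)$. Then $\Xi_\Lambda$ is a $K'$-invariant element of $\cS(U_v)\otimes I(s)$. If $L'$ is a self-dual lattice in a space $U_v\oplus W'$ and $L'\cap U_v=\Lambda$, then $1_{L'}$ is $K'$-invariant. It follows that $\Xi_\Lambda(u)$ is the standard section of the function $1_{L'}(u+\cdot)$ on $W'$.

Compute the density of $T$ in the self-dual lattice of rank $n+2i$ by integrating first over the last vector. This gives
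\begin{equation}\label{eq:FJ}
\cW_{T,v}(s)=\sum_\Lambda\alpha_\Lambda(s)\,\cW_{m'}(\Xi_\Lambda(u),s)
\end{equation}
for $s=s_0+i$. Here $\alpha_\Lambda(s)$ is, up to a factor depending only on $T^\flat$, the density of the representations of $T^\flat$ with saturation $\Lambda$. It is a polynomial in $q_v^{-2s}$; see the proof of \cite[Theorem 3.5.1]{LZ}. Hence \eqref{eq:FJ} holds for all $s$.

Differentiate \eqref{eq:FJ} at $s_0$. The derivatives of the $\alpha_\Lambda$, and of the $L$-factors in \eqref{eq:siegel}, contribute values of $\theta_U\cdot\mathrm{Eis}$ on $K'$-invariant vectors. So, for a suitable Haar measure on $\rU(W)(\bA_f)$, the series formed from the right sides of Theorem \ref{thm:local} is congruent modulo $\cA^{K'}$ to
\begin{equation}\label{eq:common}
\sum_\Lambda\alpha_\Lambda(s_0)\sum_{u\in U}\varphi_U(u)\,\bq^{(u,u)}\,\Psi^\an(\Xi_\Lambda(u)\otimes\varphi_W).
\end{equation}

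The series formed from the left sides is $\sum_m\lambda(\cZ(m,\varphi)\cdot\cZ(T^\flat,\varphi^\flat))\bq^m$. The vertical part of $\cZ(T^\flat,\varphi^\flat)$ contributes an element of $\cA^{K'}$, by Lemma \ref{lem:vertical} for $\cX_V$. The generic fibre of $\cZ(T^\flat,\varphi^\flat)$ is a union of Shimura varieties for $W$, one for each orbit $K_vg^{-1}\bx^\flat$ in $L_v^{r-1}$. Such a variety maps to $\cX_V$ by the chart $gL_v$, and in our normalization it is weighted by the density of the orbit. Its closure contributes
\[
\sum_{u\in U}\varphi_U(u)\,\bq^{(u,u)}\,\Psi_{gL_v}\big(1_{gL_v}(u+\cdot)\otimes\varphi_W\big)
\]
times that weight, since the frames $(\bx^\flat,u+x')$ and $(\bx^\flat,x')$ differ by a matrix of determinant one. By Proposition \ref{prop:comparison} and the $K'$-invariance of $1_{gL_v}$, we may replace $\Psi_{gL_v}$ by $\Psi^\an$ modulo $\cA^{K'}$. Grouping the orbits according to $\Lambda=gL_v\cap U_v$ gives \eqref{eq:common} again. This proves the claim.

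\subsubsection{}
Suppose that $v(m)=0$. After a change of basis we have $T=\diag(T',m)$. Over $\cZ(m)$ the abelian scheme splits as $A'\times A_0$. So $\cZ(m)$ is a union of smooth models of signature $(p-1,q)$, on which $\cZ(T)$ is the derived special cycle of $T'$. The bundle $\cF$ and its frame each acquire one trivial summand, $P_T=P_{T'}$, and $n-r$ is unchanged. Thus $\Err(T,\cdot)=0$ by induction.

Lemma \ref{lem:vanish} now gives $f=0$. Only finitely many $T$ contribute to a given coefficient of $f$. If the support of $\varphi_U$ is close enough to $u_0$, then $T_0$ is the only matrix contributing to its coefficient. So $\Err(T_0,\varphi^\flat\otimes\varphi)=0$, and \S\ref{sss:err} completes the proof. \qed

\section{Archimedean heights}

The archimedean theorem of \cite{GS} assumes $q=1$ in order to determine the action of the maximal compact subgroup of $\rU(r,r)$ on a Schwartz form $\nu$. We determine this action in general, after which their argument applies.

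\subsection{The form $\nu$ in arbitrary signature}
Recall from \cite[\S\S2.2, 2.4]{GS} the superconnection $\nabla_\bx$ on $\wedge(\cE^r)$. Up to a Gaussian factor and a power of $i/2\pi$, the form $\nu_i(\bx)$ is the part of degree $2rq-2$ of $\mathrm{tr_s}(N_i\exp\nabla_\bx^2)$, where $N_i$ is the number operator of the $i$-th copy of $\cE$. One has $\nu=\sum\nu_i$ and $\nu_i(0)=c_{q-1}c_q^{r-1}$.

\begin{lemma}\label{lem:nu}
For every $q$, the form $\nu_r$ is a highest weight vector for $\rU(r)\times\rU(r)$, of the same weight as for a space of signature $(n-1,1)$.
\end{lemma}
\begin{proof}
Work at a base point of the symmetric domain. Let $x_{\alpha i}$, $1\le\alpha\le p$, be the positive coordinates of $x_i$, and let $\xi_{\alpha\mu}$, $1\le\mu\le q$, be the standard basis of $(1,0)$-forms. Let $\iota_{i\mu}$ and $\varepsilon_{i\mu}$ be the contractions and exterior multiplications on $\wedge(\cE^r)$. Put $A_{\alpha i}=\sum_\mu\xi_{\alpha\mu}\iota_{i\mu}$ and $B_{\alpha i}=\sum_\mu\bar\xi_{\alpha\mu}\varepsilon_{i\mu}$. Apart from its scalar term, $\nabla_\bx^2$ is
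\[
\sum_{\alpha,i}\big(k_1\bar x_{\alpha i}A_{\alpha i}+k_1x_{\alpha i}B_{\alpha i}+k_2B_{\alpha i}A_{\alpha i}\big),
\]
with constants $k_1,k_2$ independent of $p,q,r$. The supertrace kills products of fewer than $2rq$ of the $\iota_{i\mu}$ and $\varepsilon_{i\mu}$. In degree $2rq-2$ we may therefore compute as if these operators anticommuted, so that the $A_{\alpha i}$ and $B_{\alpha i}$ commute.

Let $\varphi^0$ be the Siegel Gaussian. Let $\mathsf D_{\alpha i}$ and $\bar{\mathsf D}_{\alpha i}$ be the creation operators, normalized to multiply $\varphi^0$ by $k_1\bar x_{\alpha i}$ and $k_1x_{\alpha i}$. The generating function of the Hermite polynomials reads
\[
\exp(A\mathsf D+B\bar{\mathsf D})\varphi^0=\exp(k_1\bar xA+k_1xB+k_2'AB)\varphi^0
\]
for a constant $k_2'$. For $q=r=1$ the Chern form of $\nabla_\bx$ in degree two is the Kudla-Millson form \cite[\S2.3]{GS}, which says that $k_2'=k_2$. Hence, with $\vartheta_{i\mu}=\sum_\alpha\xi_{\alpha\mu}\mathsf D_{\alpha i}$, the form $\nu_r$ is a constant multiple of
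\[
\sum_\mu\ \prod_{(i,\mu')\ne(r,\mu)}\vartheta_{i\mu'}\bar\vartheta_{i\mu'}\ \varphi^0 .
\]
The product over all $(i,\mu')$ is the Kudla-Millson form, of scalar weight $n$. The two factors $\rU(r)$ act linearly on the index $i$ of the $\vartheta_{i\mu}$ and of the $\bar\vartheta_{i\mu}$, and these elements anticommute. Omitting $\vartheta_{r\mu}$ and $\bar\vartheta_{r\mu}$ therefore gives the last basis vector in the dual of each of these two representations, twisted by the scalar weight. This description does not involve $q$, and for $q=1$ it is that of \cite[\S2.5]{GS}.
\end{proof}

For $r=1$, the formula in the proof is that of the form $\psi$ of Funke and Hofmann, who suggested that $\psi$ and $\nu$ should agree \cite{FH}.

\subsection{The integral of the Green current}
\begin{proposition}\label{prop:arch}
For every $\eta\in R$ of degree $(p-r)q+1$ and every $T=\diag(0,S)$,
\[
\sum_{i=1}^d\int_{X_i}\mathfrak g(T,y,\varphi)\wedge\eta=-a(\eta)\big(C_T'(y,s_0)-\kappa(T)\big).
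\]
\end{proposition}
\begin{proof}
We follow \cite[\S5.3]{GS}. Dividing $\nu_i\wedge\eta$ by the invariant volume form of mass one gives a Schwartz function with value $a(\eta)$ at zero. By Lemma \ref{lem:nu} and multiplicity one in the degenerate principal series, its Siegel-Weil section is $a(\eta)\widetilde\Phi_i(s_0)$, in the notation of \cite[\S3.4]{GS}. It is shown there that $(s-s_0)\sum_i\widetilde\Phi_i(s)$ is obtained from the scalar section by a lowering operator, which acts on Fourier coefficients as the derivative along the dilations of $y$.

The current $\mathfrak g^{\mathtt o}$ of \cite[\S4.4]{GS} is the regularized integral over $u\ge1$, against $du/u$, of the $T$-th coefficient at $uy$ of the theta series of $\nu$. Applying the Siegel-Weil formula on each $X_i$ gives
\[
\sum_i\int_{X_i}\mathfrak g^{\mathtt o}(T,y,\varphi)\wedge\eta=a(\eta)\mathop{\mathrm{CT}}_{z=0}\int_1^\infty\frac{d}{du}C_T'(uy,s_0)\,u^{-z}\,du,
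\]
where $\mathrm{CT}$ is the constant term of the Laurent expansion.

Let $y''$ be the lower right block of $y$ of size $t$, and put $l(y)=\log\Nm(\det y/\det y'')$. By the last two propositions of \cite[\S5.2]{GS},
\[
C_T'(uy,s_0)=\kappa(T)+\beta(T)\,l(uy)+G(u),\qquad G(u)\to0,\quad G'(u)=O(u^{-1-\varepsilon}).
\]
For $s_0>0$ their proofs use nothing about $V$ beyond the regularity of the Eisenstein series at $s_0$. The constant term is thus $\kappa(T)+\beta(T)l(y)-C_T'(y,s_0)$. Finally, $\mathfrak g$ is obtained from $\mathfrak g^{\mathtt o}$ by subtracting $\log(\det y/\det y'')\,\delta_{Z(T,\varphi)}\wedge c_{q-1}c_q^{r-t-1}$ on each $X_i$. By \eqref{eq:geomSW} this removes $a(\eta)\beta(T)l(y)$.
\end{proof}

\section{The arithmetic Siegel-Weil formula}

We now add up the local terms. Putting $T$ in block form translates the section defining the Eisenstein series at places dividing $\Delta$. As in \cite[\S5.2]{GS} we allow such translates of standard sections; the next proof shows that this does not affect $\kappa(T)$ in $\bC_\Delta$.

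\subsection{Non-degenerate coefficients}
\begin{proposition}\label{prop:height}
If $\eta\in I_r$ and $T\gg0$, then
$h(\widehat\eta\mid\cZ(T,\varphi))=-a(\eta)\big(\kappa(T)-\rho_r\beta(T)\big)$.
\end{proposition}
\begin{proof}
We may assume that $\eta=c_j(\cF)\eta'$, and that $T$ is integral away from $\Delta$, since otherwise both sides vanish. On each complex fibre of $Z(T,\varphi)$ the decomposition $\cF=\cO^r\oplus Q$ is orthogonal, and the Gram matrix of $\cO^r$ is a conjugate of $T$. On a horizontal component, $\widehat c_j(\cO^r\oplus\cQ)$ is therefore the class of the form $-\log\det T\cdot c_{j-1}(Q)$. Passing from this model to $\cF$, and adding the vertical components, contributes the local heights. The places of $\mathbf k$ above $v$ have total weight $2\log q_v$ in our normalization. By Theorem \ref{thm:local},
\[
h(\widehat\eta\mid\cZ(T,\varphi))=\Big(2\sum_{v\nmid\Delta}\delta_v(T)\log q_v-\log\Nm\det T\Big)\deg(\partial\eta\mid Z(T,\varphi)).
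\]
The last factor is $a(\eta)\beta(T)$, by \eqref{eq:geomSW} and Lemma \ref{lem:schubert}.

For $v\mid\Delta$, the function $\cW_{T,v}$ is a Laurent polynomial in $q_v^{-s}$ with algebraic coefficients. The product of the other factors of \eqref{eq:betas} is algebraic at $s_0$, by the Siegel-Klingen theorem. So the derivatives at these places vanish in $\bC_\Delta$, as do those of the Euler factors at $\Delta$. Differentiating \eqref{eq:betas} and \eqref{eq:siegel} gives
\[
\kappa(T)=\Big(\rho_r+\log\Nm\det T-2\sum_{v\nmid\Delta}\delta_v(T)\log q_v\Big)\beta(T).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nondeg}]
For $T\gg0$, add Propositions \ref{prop:arch} and \ref{prop:height}. For the other non-degenerate $T$ the cycle is empty and $\beta(T)=\kappa(T)=0$, so Proposition \ref{prop:arch} suffices.
\end{proof}

\subsection{Arithmetic volumes}
Suppose now that $E$ is abelian, so that $E\subset\bQ(\mu_f)$ with $f$ invertible on $\cX$.

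\subsubsection{}
We recall the theorem of Maillot and R\"ossler \cite[\S7]{MR}. Consider a polarized abelian scheme with a compatible action of $\mathbb Z[\mu_f]$ over a regular arithmetic variety on which $2f$ is invertible. Let $H_u$, for $u\in(\mathbb Z/f)^\times$, be the eigenbundles of its first Hodge cohomology, with their Hodge metrics. Let $l\ge1$, and let $\chi$ be a character with $\chi(-1)=(-1)^l$. Then, in the arithmetic Chow group with $\overline\bQ$-coefficients,
\[
\sum_u\chi(u)\,\widehat{\mathrm{ch}}_l(H_u)=-\Big(2\frac{L'}{L}(1-l,\chi)+\sum_{i<l}\frac1i\Big)\sum_u\chi(u)\,\mathrm{ch}_{l-1}(H_u^{1,0}).
\]

Apply this to $A\otimes_{O_E}\mathbb Z[\mu_f]$ and to the $d$ characters of $\mathrm{Gal}(E/\bQ)$ of the parity of $l$. The product of their $L$-functions is $L(s,\epsilon^l)$. Let $l\ge2$. For characters of the other parity the left side vanishes, because $H_{-u}$ is dual to $H_u$. On the right side only $\sigma$ and $\bar\sigma$ contribute, and they contribute equally, since $\mathrm{ch}_{l-1}(\cF)=-\mathrm{ch}_{l-1}(\cE)$ in cohomology. The bundle $\cH$ is an eigenbundle twisted by a line bundle from the base, and this twist does not affect heights when $l\ge2$. Fourier inversion and Newton's identities give, for every cycle $\cY$ on $\cX$,
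\begin{equation}\label{eq:MR}
h(\widehat c_l(\cH)\,\widehat\xi\mid\cY)=-\alpha_l\deg(\mathsf p_{l-1}\,\xi\mid Y),\qquad\alpha_l=2\frac{L'}{L}(1-l,\epsilon^l)+d\sum_{i<l}\frac1i .
\end{equation}
For $l=1$ the same formula holds with some constant $\alpha_1$, whose value we do not need.

\begin{lemma}\label{lem:volume}
If $\eta\in I_r$, then $b(\eta)=\rho_r\,a(\eta)$.
\end{lemma}
\begin{proof}
Write $a_r$ and $b_r$ to show the genus, and put $\rho_0=0$. Let $\eta=c_j(\cF)\eta'$ and $l=n-r+1$. By Lemma \ref{lem:schubert}, $\eta c_q=(-1)^qc_{j+q}(\cH)\eta'+\eta_1$ with $\eta_1\in I_{r-1}$. If $r=1$ then $\eta_1=0$. If $r>1$ then $a_{r-1}(\eta_1)=a_r(\eta)$. By induction, $b_{r-1}(\eta_1)=\rho_{r-1}a_r(\eta)$ in both cases.

By \eqref{eq:MR} and Lemma \ref{lem:schubert}, the other summand contributes $\alpha_{j+q}a_r(\eta)$ to $b_{r-1}(\eta c_q)$, and $a_r(\eta)=0$ unless $j+q=l$. Together with \eqref{eq:rescale} this gives
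\[
b_r(\eta)=\big(\rho_{r-1}+\alpha_l-d(\gamma+\log4\pi)\big)\,a_r(\eta).
\]
In $\bC_\Delta$, the functional equation reads
\[
\frac{L'}{L}(l,\epsilon^l)+\frac{L'}{L}(1-l,\epsilon^l)=d\Big(\log2\pi-\frac{\Gamma'}{\Gamma}(l)\Big).
\]
Since $\frac{\Gamma'}{\Gamma}(l)=\sum_{i<l}\frac1i-\gamma$, the number $\alpha_l-d(\gamma+\log4\pi)$ is the $l$-th term of \eqref{eq:rho}.
\end{proof}

\subsection{Kudla's conjecture on heights}
For $q=1$, the following statement is the formula for Faltings heights to which \cite[\S5.5]{GS} reduces Kudla's conjecture when $s_0>0$.

\begin{theorem}\label{thm:faltings}
Suppose that $E/\bQ$ is abelian. For all $1\le r\le p$, all $\eta\in R$ of degree $(p-r)q+1$, and all $T$ of any rank $t$,
\[
h\big(\widehat\eta\,\widehat e^{\,r-t}\mid\cZ(T,\varphi)\big)=b(\eta)\,\beta(T)-a(\eta)\,\kappa(T).
\]
\end{theorem}
\begin{proof}
Suppose first that $T\gg0$. By \eqref{eq:split} it is enough to treat $\eta\in I_r$ and $\eta\in J$. The first case is Proposition \ref{prop:height} combined with Lemma \ref{lem:volume}. In the second case $a(\eta)=0$. Formula \eqref{eq:MR} turns both remaining heights into geometric degrees, and the assertion becomes \eqref{eq:geomSW}.

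Next let $T=\diag(0,S)$ with $S\gg0$ and $t>0$. Apply the case just proved in genus $t$ to $\eta c_q^{r-t}$, whose constant $a$ is $a(\eta)$. By \eqref{eq:rescale} and \eqref{eq:geomSW}, replacing $\widehat c_q^{\,r-t}$ by $\widehat e^{\,r-t}$ changes the two sides by the same amount.

For $T=0$ both sides are $\varphi(0)b(\eta)$. In the remaining cases both vanish.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Substitute Theorem \ref{thm:faltings} and Proposition \ref{prop:arch} in \eqref{eq:defdeg}. The terms involving $\kappa(T)$ cancel, and $\beta(T)=C_T(y,s_0)$.
\end{proof}

The hypothesis on $E$ entered only through \eqref{eq:MR}. Theorem \ref{thm:main} therefore holds for any $\cX$ that satisfies \eqref{eq:MR}, as the conjecture of Maillot and R\"ossler predicts in general.

\end{document}
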